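\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fr}{Fr}

\newcommand{\kk}{\Bbbk}
\newcommand{\g}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\uHom}{\underline{\Hom}}
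\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sE}{\mathsf E}
\newcommand{\bO}{\overline\Omega}

\title[Lie algebra cohomology in $\Ver_p$ and finite generation]
{Chevalley-Eilenberg cohomology of arbitrary Lie algebras in the Verlinde category, and finite generation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\kk$ be algebraically closed of characteristic $p\geq5$. Etingof and Hu
proved that a linearly reductive Lie algebra $\g$ in $\Ver_p^+$ has
Chevalley-Eilenberg cohomology $\wedge E_\g^*\otimes V^\g$, where $E_\g$ is
built from the Frobenius twists of the multiplicity spaces of $\g$. We extend
this theorem to every Lie algebra in $\Ver_p$. The invariants $V^\g$ are
replaced by derived invariants, and the tensor product is twisted by a
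polynomial algebra of characteristic classes, with one generator of degree
$m+1$ for each summand $L_m$ of $\g$, $2\leq m\leq p-2$. For invariantless $\g$
in $\Ver_p^+$, these classes vanish exactly when $\g$ is linearly reductive,
which gives a converse to the theorem of Etingof and Hu.

We then show that, for general linear groups, powers of the characteristic
classes extend from the Frobenius kernel to larger finite subgroups. It follows
that every finite group scheme in $\Ver_p$ has finitely generated cohomology.
This proves the finite generation conjecture of Etingof and Ostrik for all
Frobenius exact finite symmetric tensor categories.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Chevalley-Eilenberg complex of an ordinary Lie algebra computes Ext groups
over its enveloping algebra. In characteristic $p$ it does not compute Ext
groups over the restricted enveloping algebra. A spectral sequence of
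Friedlander and Parshall \cite{FP86} shows that the two theories differ by a
polynomial algebra on generators of degree $2$, and this algebra is the starting
point of the theorem of Friedlander and Suslin \cite{FS97} on finite generation
of cohomology. We show that in the Verlinde category such a polynomial algebra
appears already for the full enveloping algebra, and that it leads to the
analogue of the Friedlander-Suslin theorem.

Fix an algebraically closed field $\kk$ of characteristic $p\geq5$. Denote the
simple objects of the Verlinde category $\Ver_p$ by
$L_1=\one,L_2,\dots,L_{p-1}=\Pi$. Those of odd index span the subcategory
$\Ver_p^+$, while $\one$ and $\Pi$ span the category of supervector spaces. For
an object $Y$ put $Y_m=\Hom(L_m,Y)$. Given a Lie algebra $\g$ in $\Ver_p$, set
\[
 E_\g:=\bigoplus_{m=2}^{p-2}\g_m^{(1)}\otimes\Pi^{\otimes(m+1)}[m],
 \qquad
 W_\g:=\bigoplus_{m=2}^{p-2}\g_m^{*(1)}\otimes\Pi^{\otimes(m+1)}[m+1],
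\]
where $(1)$ is the Frobenius twist and $[n]$ places an object in degree $n$.

Etingof and Hu \cite[Theorem~1.1]{EH26} proved that if $\g$ lies in $\Ver_p^+$
and is \emph{linearly reductive}, meaning that its finite modules are
semisimple, then
\begin{equation}\label{eq:EH}
 H^\bullet_\CE(\g,V)\cong\wedge E_\g^*\otimes V^\g
\end{equation}
for every finite $\g$-module $V$. Without linear reductivity the formula fails,
already for the abelian Lie algebra $L_3$. Our main theorem gives the formula
that holds for all Lie algebras in $\Ver_p$.

Let $U=U(\g)$. We write $D(U,V)$ for the bar cochain complex, and
$H^\bullet(U,V)$ for its cohomology, the internal Ext from $\one$ to $V$. The
standard complex $\cQ$ of free $U$-modules, for which
$C^\bullet_\CE(\g,V)=\uHom_U(\cQ,V)$, is a differential graded (dg) Hopf algebra
with $\cQ_0=U$. Let $R_\g=H^\bullet(\cQ,\one)$ be its Ext algebra. There are
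canonical maps
\[
 \chi:R_\g\longrightarrow H^\bullet(U,\one),
 \qquad
 \iota:H^\bullet_\CE(\g)\longrightarrow H_\bullet(\cQ)^*,
\]
induced by $U\subset\cQ$ and by $\uHom_U(\cQ,\one)\subset\uHom(\cQ,\one)$. We
call the image of $\chi$ the algebra of \emph{characteristic classes} of $\g$.

\begin{theorem}[Main theorem]\label{thm:main}
Let $\g$ be any Lie algebra in $\Ver_p$ and $V$ a finite $\g$-module.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.3em]
\item The Hopf algebra $H_\bullet(\cQ)$ is canonically $\wedge E_\g$, and $R_\g$
is isomorphic to the polynomial algebra $SW_\g$.

\item There are a twisting cochain $\tau:\wedge E_\g^*\to D(U,\one)$,
independent of $V$, and a chain of quasi-isomorphisms, natural in $V$,
\[
 C^\bullet_\CE(\g,V)\simeq D(U,V)\otimes_\tau\wedge E_\g^*.
\]
They give a spectral sequence
\[
 \Tor^{R_\g}_k\bigl(H^\bullet(U,V),\one\bigr)^n
 \Longrightarrow H^{n-k}_\CE(\g,V),
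\]
where $R_\g$ acts through $\chi$ and $n$ is the internal degree.

\item There is a spectral sequence of $R_\g$-modules
\[
 \sE_2^{i,j}=R_\g^i\otimes H^j_\CE(\g,V)\Longrightarrow H^{i+j}(U,V).
\]
The algebra $H^\bullet(U,\one)$ is finitely generated, and $H^\bullet(U,V)$ is a
finitely generated module over it. If $\g_{p-1}=0$, then $H^\bullet(U,V)$ is
finitely generated over $R_\g$.

\item Suppose that $\g_1=\g_{p-1}=0$. The following are equivalent:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\g$ is linearly reductive;
\item $\chi$ vanishes in positive degrees;
\item the characteristic classes of positive degree are nilpotent;
\item $\iota:H^\bullet_\CE(\g)\to\wedge E_\g^*$ is an isomorphism;
\item $\iota$ is nonzero in the top degree $\sum_m m\dim\g_m$.
\end{enumerate}
When they hold, so does \eqref{eq:EH}.
\end{enumerate}
\end{theorem}

A linearly reductive Lie algebra in $\Ver_p^+$ has $\g_1=0$
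\cite[Proposition~2.5]{EH26}. So \eqref{eq:EH} is the case of the theorem in
which the twist disappears, and (iv) supplies its converse.

The characteristic classes have a second use. A finite tensor category has
\emph{finitely generated cohomology} if $\Ext^\bullet(\one,\one)$ is a finitely
generated algebra and each $\Ext^\bullet(\one,V)$ is a finitely generated module
over it. Etingof and Ostrik conjectured that this always holds
\cite[Conjecture~2.18]{EO04}. The conjecture is open even for symmetric
categories; see the introduction of \cite{CF26}. For a finite group scheme $K$
in $\Ver_p$, let $\Rep K$ be the category of all its representations in
$\Ver_p$.

\begin{theorem}\label{thm:fg}
For every finite group scheme $K$ in $\Ver_p$, the category $\Rep K$ has
finitely generated cohomology.
\end{theorem}

\begin{corollary}\label{cor:EO}
Every finite symmetric tensor category over $\kk$ which admits a symmetric
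tensor functor to $\Ver_p$ has finitely generated cohomology.
\end{corollary}

By \cite{EO21}, these are exactly the Frobenius exact finite symmetric tensor
categories. For $p=2$ and $p=3$ the corresponding statements are the theorems of
Friedlander-Suslin \cite{FS97} and Drupieski \cite{Dru16}.

Here is an outline of the proofs. The computation of $H_\bullet(\cQ)$ in
\cite{EH26} does not depend on linear reductivity, and we extend it to $\Ver_p$.
In place of the exactness of invariants, we then use Koszul duality between
$\cQ$ and its cochain algebra, which turns out to be formal with polynomial
cohomology. For Theorem~\ref{thm:fg} we apply the same argument to a truncated
de Rham complex of the Frobenius kernel of $GL(X)$. The quotient by this kernel
is an ordinary reductive group, and it acts on a model of the cochain algebra.
The obstructions to extending $p^r$-th powers of characteristic classes lie in
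odd degree cohomology groups of this ordinary group. We show that these groups
vanish when $X$ is large, using the invariant theory of quivers.

Section~2 fixes conventions, and Section~3 proves the main theorem. Section~4
gives examples. Section~5 proves Theorem~\ref{thm:fg} and
Corollary~\ref{cor:EO}, and compares them with earlier work.

\section{Preliminaries}

\subsection{Even and odd objects}

We work in the ind-completion of $\Ver_p$ and call the objects of $\Ver_p$
itself \emph{finite}. By semisimplicity, $\otimes$, $\Hom$ and the internal Hom
$\uHom$ are exact. Complexes obey the Koszul sign rule, and commutativity is
meant in the graded sense. Duality exchanges homological degree $n$ with
cohomological degree $n$.

For $2\leq m\leq p-2$ one has
\begin{equation}\label{eq:powers}
 S^iL_m=0\ \ (i>p-m),\qquad \wedge^jL_m=0\ \ (j>m),\qquad
 S^{p-m}L_m\otimes\wedge^mL_m\cong\Pi^{\otimes(m+1)};
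\end{equation}
see \cite[Proposition~2.4]{EOV17} and \cite[Proposition~5.1]{Eti18}. Hence, for
a simple object $L$,
\begin{equation}\label{eq:pth}
 S^pL=0\ \text{ unless }L=\one,\qquad \wedge^pL=0\ \text{ unless }L=\Pi.
\end{equation}

Call a graded object \emph{even} if its part of degree $n$ is a sum of copies of
$\Pi^{\otimes n}$ for all $n$, and \emph{odd} if it is a sum of copies of
$\Pi^{\otimes(n+1)}$. A morphism of degree one between even objects is zero.

Let $E$ be a finite odd object in positive homological degrees. The free
commutative algebra $\wedge E=\bigoplus_k\wedge^kE$ is a tensor product of
exterior algebras. It is a finite Hopf algebra with dual $\wedge E^*$, and its
primitive subobject is $E$. We call $k$ the \emph{word length}. Let $W$ be $E^*$
with all degrees raised by one. Then $W$ is even. Its free commutative algebra
$SW$ is the ordinary polynomial algebra on the multiplicity spaces of $W$, with
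the part of degree $n$ tensored by $\Pi^{\otimes n}$. In particular $SW$ is
Noetherian.

\subsection{Chevalley-Eilenberg complexes}

A Lie algebra in $\Ver_p$ is a finite object $\g$ with a skew-symmetric bracket
which satisfies the Jacobi identity and the PBW property $\gr U(\g)=S\g$. The
last condition is automatic in $\Ver_p^+$, and in general it is equivalent to
the $p$-Jacobi identity \cite[Theorem~6.6]{Eti18}. The Chevalley-Eilenberg
complex is $C^n_\CE(\g,V)=\wedge^n\g^*\otimes V$ with the usual differential.

Put $\Lambda^n\g=(\wedge^n\g^*)^*\subset\g^{\otimes n}$. The natural Hopf
algebra map $\wedge\g\to\Lambda\g$ is an isomorphism in degrees less than $p$,
and it is compatible with direct sums \cite[Lemma~2.2]{EH26}. For the object
$\Pi$, the algebra $\Lambda\Pi$ is a divided power algebra on one generator.

\subsection{Bar cochains and twisting cochains}

Let $Q$ be an augmented dg algebra in nonnegative homological degrees. Let $BQ$
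be its normalized bar construction, so that $Q\otimes BQ\to\one$ is the bar
resolution. Let $M$ be a dg $Q$-module in nonnegative cohomological degrees,
finite in each degree. Set
\[
 D(Q,M):=\uHom_Q(Q\otimes BQ,M),\qquad D(Q):=D(Q,\one),
\]
and write $H^\bullet(Q,M)$ for the cohomology. Convolution makes $D(Q)$ a dg
algebra and $D(Q,M)$ a right dg module over it. The filtration by bar length is
finite in each degree. Thus $D(Q,-)$ is exact and preserves quasi-isomorphisms.

We recall some standard Koszul duality; see \cite[Chapters~2--3]{LV12}. For $E$
and $W$ as above, let $T=D(\wedge E)$. This is the free algebra on shifted
copies of the objects $\wedge^kE^*$, $k\geq1$, and the differential of the
$k$-th of them lies in the subalgebra generated by the preceding ones. There is
a natural quasi-isomorphism $T\to SW$.

A dg algebra map $T\to D$ is the same as a \emph{twisting cochain}, that is, a
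degree one morphism $\tau:\wedge E^*\to D$ which kills $\one$ and satisfies
$d\tau+\tau*\tau=0$. For a right dg $D$-module $P$, the complex
$P\otimes_\tau\wedge E^*$ is $P\otimes\wedge E^*$ with differential
\[
 d_P\otimes1+(\mathrm{act}\otimes1)(1\otimes\tau\otimes1)(1\otimes\Delta).
\]
Word length gives a finite filtration with associated graded complex
$P\otimes\wedge E^*$, so this construction preserves quasi-isomorphisms. The
augmentation $T\otimes_\tau\wedge E^*\to\one$ is a quasi-isomorphism.

\begin{definition}
A cocommutative dg Hopf algebra $Q$ in nonnegative homological degrees is
\emph{of exterior type $E$} if $H_\bullet(Q)\cong\wedge E$ as Hopf algebras and
each $Q_n$ is a free left $Q_0$-module on a finite object.
\end{definition}

\section{Proof of the main theorem}

\subsection{The Koszul complex}

The Koszul complex $SY\otimes\Lambda Y$ of a finite object $Y$ is a dg Hopf
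algebra. It has a \emph{diagonal} grading, in which both copies of $Y$ have
degree one. Let $\overline\Lambda Y\subset\Lambda Y$ be the subalgebra generated
by $Y$; it is finite. Define $E_Y$ by the formula for $E_\g$, and define
$\overline E_Y$ by extending that sum to $2\leq m\leq p-1$. The following is
essentially \cite[Proposition~5.1 and Corollary~5.2]{Eti18}.

\begin{lemma}\label{lem:koszul}
There are natural Hopf algebra isomorphisms
\[
 H_\bullet(SY\otimes\Lambda Y)\cong\wedge E_Y,\qquad
 H_\bullet(SY\otimes\overline\Lambda Y)\cong\wedge\overline E_Y,
\]
with generators in diagonal degree $p$.
\end{lemma}

\begin{proof}
Let $Y=L_m$ with $2\leq m\leq p-2$, so that
$\Lambda Y=\overline\Lambda Y=\wedge Y$. The anticommutator of the Koszul and de
Rham differentials on $SY\otimes\wedge Y$ is the diagonal degree. So each of the
two differentials is acyclic in diagonal degrees prime to $p$. By
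\eqref{eq:powers}, the largest diagonal degree is $p$, and there the complex has
the single term $\Pi^{\otimes(m+1)}[m]$. Hence both differentials have homology
\begin{equation}\label{eq:simple}
 \one\oplus\Pi^{\otimes(m+1)}[m],
\end{equation}
with the second summand in diagonal degree $p$. The grading forces this summand
to be primitive and to have square zero.

For $Y=\one$ the Koszul complex resolves $\one$. For $Y=\Pi$ it has a basis
$\gamma_n$, $x\gamma_n$ $(n\geq0)$ with $d\gamma_n=x\gamma_{n-1}$, so it also
resolves $\one$. The subcomplex $S\Pi\otimes\overline\Lambda\Pi$ is given by
$n<p$. It has the extra class $x\gamma_{p-1}$, so its homology is
\eqref{eq:simple} with $m=p-1$.

The general case follows from the K\"unneth formula. The homology in diagonal
degree $p$ is an additive functor of $Y$, and a scalar $\lambda$ acts on it by
$\lambda^p$. This identifies its multiplicity spaces with the $Y_m^{(1)}$,
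naturally in $Y$.
\end{proof}

The next lemma is the argument of \cite[Proposition~3.3 and Lemma~3.4]{EH26},
with parity in place of degree.

\begin{lemma}\label{lem:filtered}
Let $Q$ be a cocommutative dg Hopf algebra with an exhaustive Hopf filtration
$\one=F_0\subset F_1\subset\cdots$ by subcomplexes. Suppose that
$H_\bullet(\gr Q)\cong\wedge E$ as Hopf algebras, where $E$ is finite and odd
and lies in positive homological degrees and in filtration degree $p$. Then
$H_\bullet(Q)\cong\wedge E$ canonically as Hopf algebras.
\end{lemma}

\begin{proof}
The spectral sequence of the filtration is multiplicative. A differential sends
$E$ to filtration degree less than $p$. The only class there is the unit, which
survives because of the counit. So $\gr H_\bullet(Q)=\wedge E$.

Let $H^+$ be the augmentation ideal of $H_\bullet(Q)$. Then $F_{p-1}H^+=0$ and
$F_pH^+=E$, so $E$ is primitive in $H_\bullet(Q)$. The image of the commutator
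map $E\otimes E\to H_\bullet(Q)$ is even and primitive. Its associated graded is
an even subobject of the primitives of $\wedge E$, hence zero. We obtain a Hopf
algebra map $\wedge E\to H_\bullet(Q)$ which is an isomorphism on associated
graded objects.
\end{proof}

\subsection{The quantized Koszul complex}

Let $\cQ=U\otimes\Lambda\g$, with the $U$-linear differential for which
$\uHom_U(\cQ,V)=C^\bullet_\CE(\g,V)$ for all modules $V$. Give $\cQ$ the graded
Hopf algebra structure of the smash product $U\ltimes\Lambda\g$ for the adjoint
action, and set $\overline\cQ=U\ltimes\overline\Lambda\g$. For $\g$ in
$\Ver_p^+$, both are the quantized Koszul complex of \cite{EH26}. In general
$\cQ$ is not generated in degrees at most one, so the Leibniz rule needs a
proof.

\begin{proposition}\label{prop:Q}
Both $\cQ$ and $\overline\cQ$ are dg Hopf algebras. They are of exterior types
$E_\g$ and $\overline E_\g$, respectively.
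\end{proposition}

\begin{proof}
The Chevalley-Eilenberg differential satisfies the Leibniz rule for cup
products, so $d$ is a coderivation of $\cQ$. Let $\mu$ be the multiplication,
and set $\delta=d\mu-\mu(d\otimes1+1\otimes d)$. Since $\mu$ is a coalgebra map,
\begin{equation}\label{eq:defect}
 \Delta\delta=(\delta\otimes\mu+\mu\otimes\delta)\Delta_{\cQ\otimes\cQ}.
\end{equation}
In degrees at most two, $\cQ$ agrees with the enveloping algebra of the dg Lie
algebra $\g\oplus\g[1]$ with $d(x[1])=x$. So $\delta$ vanishes on
$(\cQ\otimes\cQ)_n$ for $n\leq2$.

Let $n\geq3$, and suppose that $\delta$ vanishes in degrees less than $n$. On
$(\cQ\otimes\cQ)_n$, the component of the right side of \eqref{eq:defect} in
$\cQ_1\otimes\cQ_{n-2}$ involves $\delta$ only in degrees $2$ and $n-1$. Hence
it is zero. The component $\cQ_{n-1}\to\cQ_1\otimes\cQ_{n-2}$ of $\Delta$ is
injective, because $\Lambda^{n-1}\g\subset\g\otimes\Lambda^{n-2}\g$. So
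$\delta=0$ in degree $n$. Thus $d$ is a derivation. It therefore preserves
$\overline\cQ$, the subalgebra generated by $\cQ_0$ and $\cQ_1$.

Filter both algebras by the sum of the PBW degree and the homological degree.
The associated graded dg Hopf algebras are $S\g\otimes\Lambda\g$ and
$S\g\otimes\overline\Lambda\g$. Now apply Lemmas~\ref{lem:koszul} and
\ref{lem:filtered}.
\end{proof}

\subsection{Characteristic classes}

In this subsection and the next, $Q$ is any dg Hopf algebra of exterior type
$E$. We put $U=Q_0$ and $R=H^\bullet(Q,\one)$, and we let
$\chi:R\to H^\bullet(U,\one)$ be restriction.

\begin{proposition}\label{prop:formal}
The algebra $R$ is commutative, and $\gr R=SW$ for the filtration by bar length.
Every lift of $W$ to $R$ gives an isomorphism $SW\cong R$, and this isomorphism
is induced by a quasi-isomorphism of dg algebras $T\to D(Q)$.
\end{proposition}

\begin{proof}
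The spectral sequence of the filtration has $\sE_1=D(\wedge E)=T$ and
$\sE_2=SW$. Since $SW$ is even, all later differentials vanish. Thus $\gr R=SW$.

For $s\geq1$ consider the dg algebra maps
\begin{equation}\label{eq:zigzag}
 D(Q)^{\otimes s}\longrightarrow\uHom\bigl((BQ)^{\otimes s},\one\bigr)
 \xleftarrow{\ \mathrm{sh}^*\ }D(Q^{\otimes s})
 \xrightarrow{\ \Delta^*\ }D(Q).
\end{equation}
Here $\Delta:Q\to Q^{\otimes s}$ is the iterated coproduct, and
$\mathrm{sh}:(BQ)^{\otimes s}\to B(Q^{\otimes s})$ is the shuffle map. By the
Eilenberg-Zilber theorem, $\mathrm{sh}$ is a split injective quasi-isomorphism,
and it is a coalgebra map \cite{EM66}. These facts are proved by universal
formulas, so they hold in our category. Hence $\mathrm{sh}^*$ is a surjective
quasi-isomorphism.

On cohomology, \eqref{eq:zigzag} gives an algebra map $R^{\otimes s}\to R$. By
naturality and the counit axiom, it restricts to the identity on each factor. So
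it is the multiplication, and the case $s=2$ shows that $R$ is commutative. A
lift of $W$ therefore extends to an algebra map $SW\to R$. This map is an
isomorphism, since it is one on associated graded objects.

Write $W$ as a sum of homogeneous invertible objects $W_1,\dots,W_s$, and lift
each of them to cocycles in $D(Q)$. The algebra $SW_i$ is also the free
associative algebra on $W_i$. We thus get dg algebra maps
\[
 T\longrightarrow SW=\bigotimes_iSW_i\longrightarrow D(Q)^{\otimes s}
 \longrightarrow\uHom\bigl((BQ)^{\otimes s},\one\bigr).
\]
Their composite lifts through $\mathrm{sh}^*$, one object of generators of $T$
at a time. Indeed, at each step the obstruction is a cocycle with values in the
kernel of $\mathrm{sh}^*$, which is acyclic and hence contractible. Composing
the lift with $\Delta^*$ gives a map $T\to D(Q)$ which induces $SW\cong R$.
\end{proof}

Let $\tau:\wedge E^*\to D(Q)$ be the corresponding twisting cochain. We use the
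same letter for its composite with the restriction $D(Q)\to D(U)$.

\subsection{Koszul duality}

\begin{proposition}\label{prop:modules}
Let $V$ be a finite $U$-module, and let $M=\uHom_U(Q,V)$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.3em]
\item There are quasi-isomorphisms, natural in $V$,
\[
 M\longleftarrow D(Q,M)\otimes_\tau\wedge E^*
 \longrightarrow D(U,V)\otimes_\tau\wedge E^*.
\]
\item There is a spectral sequence of $R$-modules
$\sE_2^{i,j}=R^i\otimes H^j(M)\Rightarrow H^{i+j}(U,V)$. If $M$ is finite, then
$H^\bullet(U,V)$ is a finitely generated $R$-module.
\end{enumerate}
\end{proposition}

\begin{proof}
Right multiplication on $Q$ makes $M$ a dg $Q$-module, and by adjunction
$D(Q,M)=\uHom_U(Q\otimes BQ,V)$. Both $Q\otimes BQ$ and $U\otimes BU$ are
resolutions of $\one$ by free $U$-modules. So restriction
\begin{equation}\label{eq:shapiro}
 D(Q,M)\longrightarrow D(U,V)
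\end{equation}
is a quasi-isomorphism. It is linear over $D(Q)\to D(U)$, and it gives the right
arrow in (i).

The canonical truncations $M_{\leq j}$ are dg submodules, because $Q_0$ consists
of cycles and $Q_{>0}$ lowers the cohomological degree. The projection
$M_{\leq j}/M_{\leq j-1}\to H^j(M)[j]$ is a quasi-isomorphism of dg modules. The
action on its target factors through $H_0(Q)=\one$, so it is trivial. Hence
$D(Q,M_{\leq j}/M_{\leq j-1})$ has cohomology $R\otimes H^j(M)[j]$. Together
with \eqref{eq:shapiro}, this gives the spectral sequence in (ii). If $M$ is
finite, the filtration is finite, and finite generation follows from the long
exact sequences because $R$ is Noetherian.

It remains to treat the left arrow in (i). For any dg module $M'$ as in
Section~2.3, set $\Phi(M')=D(Q,M')\otimes_\tau\wedge E^*$. Evaluation on the
empty bar and the counit of $\wedge E^*$ define a natural morphism
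$\Phi(M')\to M'$. It is a chain map, since $\tau$ takes values in cochains of
positive degree, and these vanish on the empty bar.

If $M'$ is a trivial module in one degree, then
$\Phi(M')=M'\otimes(D(Q)\otimes_\tau\wedge E^*)$. In this case $\Phi(M')\to M'$
is a quasi-isomorphism, because $T\to D(Q)$ and
$T\otimes_\tau\wedge E^*\to\one$ are. The functor $\Phi$ is exact and preserves
quasi-isomorphisms. By induction on $j$, the map $\Phi(M_{\leq j})\to M_{\leq j}$
is a quasi-isomorphism. Finally, $M/M_{\leq j}$ and $\Phi(M/M_{\leq j})$ lie in
degrees at least $j$. So $\Phi(M)\to M$ is an isomorphism on cohomology in
degrees less than $j$, for every $j$.
\end{proof}

\subsection{End of proof of Theorem~\ref{thm:main}}

Part (i) follows from Propositions~\ref{prop:Q} and \ref{prop:formal}.

For $Q=\cQ$ the module $M$ is $C^\bullet_\CE(\g,V)$, so
Proposition~\ref{prop:modules}(i) gives the quasi-isomorphisms in (ii). Filter
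the twisted product by word length. The first page is
$H^\bullet(U,V)\otimes\wedge E_\g^*$, and its differential is the Koszul
differential for the action of $W_\g\subset R_\g$. So the second page is the
stated Tor.

The spectral sequence in (iii) is that of Proposition~\ref{prop:modules}(ii). If
$\g_{p-1}=0$, then $M$ is finite, so $H^\bullet(U,V)$ is finitely generated over
$R_\g$. For arbitrary $\g$, apply the proposition to $\overline\cQ$, for which
$M$ is always finite. It shows that $H^\bullet(U,\one)$ and $H^\bullet(U,V)$ are
finitely generated modules over the image of a polynomial algebra in
$H^\bullet(U,\one)$. This proves (iii).

In (iv), both $U$ and $\cQ$ are finite, and $\Rep\g$ is a finite tensor
category. Projective objects of such a category are injective
\cite[Proposition~2.3]{EO04}. So it is semisimple as soon as $\one$ has finite
projective dimension.

The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) are clear. If (c) holds,
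the image of $\chi$ is finite. By (iii), $H^\bullet(U,V)$ is then finite for
each of the finitely many simple modules $V$. Thus $\one$ has finite projective
dimension, which gives (a).

If (a) holds, then $\uHom_U(-,V)$ is exact. Since $U$ acts on $H_\bullet(\cQ)$
through $H_0(\cQ)=\one$, we get, as in \cite{EH26},
\[
 H^\bullet_\CE(\g,V)=\uHom_U(\wedge E_\g,V)=\wedge E_\g^*\otimes V^\g.
\]
For $V=\one$ this identification is $\iota$. This proves \eqref{eq:EH} and (d),
and (d) implies (e).

Finally, assume (e), and let $n=\sum m\dim\g_m$. This is the top degree of
$\cQ$, so $H_n(\cQ)$ is an invertible trivial submodule of
$\cQ_n=U\otimes\Lambda^n\g$. Dualizing (e), we see that the composite
$H_n(\cQ)\to\cQ_n\to\one\otimes_U\cQ_n$ is nonzero. Its target is a trivial
module, so the composite is split injective. Hence $H_n(\cQ)$ is a direct
summand of a free module. Therefore $\one$ is projective, which gives (a).
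\qed

\section{Examples}

\subsection{Low degrees}

Suppose that $E_\g\neq0$, and let $m\geq2$ be the least index with $\g_m\neq0$.
Then $R_\g$ vanishes in degrees $1,\dots,m$. By Theorem~\ref{thm:main}(iii), we
have $H^n(U,V)\cong H^n_\CE(\g,V)$ for $n<m$, and there is an exact sequence
\[
 0\to H^m(U,V)\to H^m_\CE(\g,V)\to
 \g_m^{*(1)}\otimes\Pi^{\otimes(m+1)}\otimes V^\g
 \xrightarrow{\ \chi\ }H^{m+1}(U,V).
\]
For example, take $\g$ in $\Ver_p^+$. The two theories then agree in degrees at
most two, and their difference in degree three is the kernel of $\chi$ on
$\g_3^{*(1)}\otimes V^\g$.

\subsection{Abelian Lie algebras}

Let $\g$ be abelian and lie in $\Ver_p^+$, so that
$H^\bullet_\CE(\g)=\wedge\g^*$. The edge map $H^\bullet(U,\one)\to\wedge\g^*$ is
an algebra map, since it is induced by a comparison map from $\cQ$ to a free
resolution of $\one$. It is bijective in degree one, hence surjective. So the
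spectral sequence in (iii) degenerates, and
$H^\bullet(U,\one)\cong R_\g\otimes\wedge\g^*$ is a free $R_\g$-module. This is
the extreme opposite to linear reductivity: only $\Tor_0$ occurs in (ii). For
$\g=L_m$ it reflects the almost Koszul property found in \cite{Eti18}.

\subsection{The map \texorpdfstring{$\iota$}{iota} is needed in the converse}

Let $\mathfrak s=\mathfrak{sl}(L_2)\cong L_3$, which is linearly reductive
\cite[Section~4]{EH26}. Let $\mathfrak a$ be its adjoint module, viewed as an
abelian Lie algebra, and put $\g=\mathfrak s\ltimes\mathfrak a$. Then
$C^\bullet_\CE(\g)=C^\bullet_\CE(\mathfrak s,\wedge\mathfrak a^*)$. The exterior
powers of $\mathfrak a^*$ are $\one,\mathfrak a,\mathfrak a,\one$. So
\eqref{eq:EH}, applied to $\mathfrak s$, shows that $H^\bullet_\CE(\g)$ is an
exterior algebra on two generators of degree $3$. It is thus abstractly
isomorphic to $\wedge E_\g^*$. However, $\mathfrak a$ has no complement in the
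adjoint module of $\g$, so $\g$ is not linearly reductive. By (iv), $\iota$
vanishes in degree $6$, and some characteristic class of degree $4$ is not
nilpotent.

\section{Applications to finite group schemes}

For a finite group scheme $K$ we write $H^\bullet(K,V)=H^\bullet(\cO(K)^*,V)$.
Thus $\Ext^\bullet_K(\one,V)=\Hom(\one,H^\bullet(K,V))$.

\subsection{Truncated differential forms}

Let $\Omega(A)$ be the de Rham algebra of a commutative algebra $A$. Let $\bO(A)$
be its quotient by the ideal generated by the $p$-th powers
$\omega^p:\Pi^{\otimes p}\to\Omega^p(A)$ of all morphisms
$\omega:\Pi\to\Omega^1(A)$. Such morphisms are even and commute with each other.
So $\omega\mapsto\omega^p$ is additive and $d(\omega^p)=0$. In particular,
$\bO(A)$ is a commutative dg algebra, functorial in $A$.

Suppose that $\omega$ factors as
$\Pi\to L\otimes L'\to\Omega^0\otimes\Omega^1\to\Omega^1$ with $L$ and $L'$
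simple. Then $\omega^p$ factors through $S^pL\otimes\wedge^pL'$. By
\eqref{eq:pth}, it vanishes unless $L=\one$ and $L'=\Pi$. Decomposing any
$\omega:\Pi\to\Omega^1(A\otimes A')$ into such terms, we obtain
\[
 \bO(A\otimes A')=\bO(A)\otimes\bO(A').
\]
Consequently $\bO(G):=\bO(\cO(G))$ is a dg Hopf algebra for every affine group
scheme $G$.

Put $A_1=\kk[x]/(x^p)$, and $A_m=SL_m$ for $m\geq2$. For every
$1\leq m\leq p-1$, the cohomology of $\bO(A_m)$ is given by \eqref{eq:simple}.
For $2\leq m\leq p-2$ there is no truncation, and this was shown in
Lemma~\ref{lem:koszul}. For $m=1$ the nontrivial class is $x^{p-1}dx$. For
$m=p-1$ we have $\bO(A_m)=\kk[\theta,d\theta]/(\theta^2,(d\theta)^p)$, and the
class is $\theta(d\theta)^{p-1}$.

\subsection{The Frobenius kernel of \texorpdfstring{$GL(X)$}{GL(X)}}

Let $X=\bigoplus_aX_a\otimes L_a$ be a finite object, and put $G=GL(X)$ and
$\g=X\otimes X^*$. Then $\g_1=\bigoplus_a\End(X_a)$. The underlying ordinary
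group is $G_0=\prod_aGL(X_a)$, and $\cO(G)$ is the localization of $S\g^*$ at
the determinants of the matrices $(t^a_{ij})$ of coordinates on $\g_1$
\cite[Section~3]{Ven22}.

The coproduct of $t^a_{ij}$ is $\sum_lt^a_{il}\otimes t^a_{lj}$ plus terms of
the form $\one\to L_m\otimes L_m\to\cO(G)\otimes\cO(G)$ with $m\geq2$. These
terms have zero $p$-th power by \eqref{eq:pth}. So the elements $(t^a_{ij})^p$
define a homomorphism to an ordinary reductive group,
\[
 \Fr:G\longrightarrow G':=\prod_aGL(Y_a),\qquad Y_a:=X_a^{(1)}.
\]
It is bijective on $\kk$-points. Let $N$ be its kernel. In coordinates centered
at the identity, $\cO(N)=S\g^*/(x^p:x\in\g_1^*)$, which is a tensor product of
algebras $A_m$. The complex $\Omega(\kk[x])$ is the tensor product of $\kk[x^p]$
with the subcomplex spanned by $x^i$ and $x^idx$ for $i<p$. Hence
\begin{equation}\label{eq:cartier}
 \bO(G)\cong\cO(G')\otimes\bO(N)
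\end{equation}
as complexes of $\cO(G')$-modules, compatibly with restriction to $N$.

\begin{lemma}\label{lem:QN}
The finite dg Hopf algebra $Q_N=\bO(N)^*$ is of exterior type
\[
 E=\bigoplus_{m=1}^{p-1}\g_m^{(1)}\otimes\Pi^{\otimes(m+1)}[m].
\]
Conjugation by $G_0(\kk)$ acts on $E$ through its natural action on the spaces
$\g_m$.
\end{lemma}

\begin{proof}
Grade $\bO(N)$ by giving the centered coordinates and their differentials degree
one. The coproduct of a coordinate $x$ is $x\otimes1+1\otimes x$ plus a
quadratic term. So the dual filtration on $Q_N$ is a Hopf filtration, and
$\gr Q_N$ is the tensor product of the duals of the $\bO(A_m)$ with their
additive coproducts. As in Lemma~\ref{lem:koszul}, its homology is $\wedge E$,
naturally in the object $\g$. Now apply Lemma~\ref{lem:filtered}, noting that
conjugation by $G_0(\kk)$ is linear in the centered coordinates. Finally, each
$(Q_N)_n$ is a Hopf module over $(Q_N)_0=\cO(N)^*$, hence is free.
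\end{proof}

From now on $E$, $W$, $R$ and $\chi:R\to H^\bullet(N,\one)$ refer to $Q_N$. By
Proposition~\ref{prop:modules}(ii),
\begin{equation}\label{eq:Nfg}
 H^\bullet(N,V)\ \text{is a finitely generated $R$-module for every }V\in\Rep N.
\end{equation}
The multiplicity space of $W$ in degree $m+1$ is $\g_m^{*(1)}$. It is naturally
a $G'$-module, and it is a direct sum of modules $Y_a\otimes Y_b^*$.

We next construct a model of $D(Q_N)$ on which $G'$ acts. Let $\mathbb G$ and
$\mathbb N$ be the dg group schemes with function algebras $\bO(G)$ and
$\bO(N)$. The Hopf subalgebra $\cO(G')\subset\bO(G)$ is killed by $d$, so $\Fr$
extends to $\mathbb G$. Consider the groupoid with objects $y\in G'$ and arrows
$(y,g):y\to y\Fr(g)$, where $g\in\mathbb G$. Let
\[
 \cD=\bigoplus_{s\geq0}\cO(G')\otimes\bigl(\bO(G)^+\bigr)^{\otimes s}
\]
be the total complex of normalized cochains on its nerve, with the cup product.
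Here $+$ denotes the augmentation ideal. Left translation of $y$ makes $G'$ act
on the dg algebra $\cD$, and every term of $\cD$ is an injective $G'$-module.
The automorphism group of the object $1$ is $\mathbb N$, so restriction gives a
dg algebra map $\cD\to D(Q_N)$.

\begin{lemma}\label{lem:model}
This map is a quasi-isomorphism. For the resulting action of $G'$ on $R$, the
identification $\gr R=SW$ is $G'$-equivariant.
\end{lemma}

\begin{proof}
Filter both complexes by $s$. The first pages are the same cochain complexes,
formed from the graded group schemes $\mathbb G_H$ and $\mathbb N_H$ with
function algebras $H^\bullet(\bO(G))$ and $H^\bullet(\bO(N))=\wedge E^*$. By
\eqref{eq:cartier}, the degree zero part of $H^\bullet(\bO(G))$ is $\cO(G')$,
and $\mathbb N_H$ is the kernel of $\mathbb G_H\to G'$. Projection to degree
zero splits this homomorphism, so $\mathbb G_H=\mathbb N_H\rtimes G'$.

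The rule
\[
 (y,g)\longmapsto yg\,(y\Fr(g))^{-1}
\]
is a functor from the groupoid of $\mathbb G_H$ to $\mathbb N_H$. It is
quasi-inverse to the inclusion of $\mathbb N_H$, the required natural
isomorphism being given by the arrows $(1,y)$. It also carries left translation
by $G'$ to conjugation. So the map of second pages is an isomorphism onto $SW$,
with $G'$ acting through its conjugation action on $\mathbb N_H$. This proves
the first claim.

A point $g\in G_0(\kk)$ induces the point $\Fr(g)$ of $\mathbb G_H$. So
conjugation by $\Fr(g)$ on $\mathbb N_H$ is induced by conjugation by $g$ on
$N$, which is described in Lemma~\ref{lem:QN}. Since $G'$ is reduced and
$G_0(\kk)\to G'(\kk)$ is bijective, the action of $G'$ on $W$ is the natural
one.
\end{proof}

\subsection{A parity vanishing lemma}

This subsection concerns only ordinary representations of $G'=\prod_aGL(Y_a)$.
Take a finite quiver on the set of indices $a$, with loops and multiple arrows
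allowed. Let $\cA=\bigoplus_d\cA_d$ be the algebra of polynomial functions on
its space of representations in the $Y_a$. This is the symmetric algebra of a
direct sum of modules $Y_a\otimes Y_b^*$. We use three known results.

\begin{enumerate}[label=\textup{(\Alph*)},leftmargin=2.3em]
\item Symmetric powers of $Y_a$, $Y_a^*$ and $Y_a\otimes Y_b^*$ have good
filtrations, and so do tensor products of modules with good filtrations. A
finite-dimensional module with a good filtration has no higher cohomology, and
the dimension of its invariants equals that of the module with the same
character in characteristic zero. See \cite[Theorem~III.1.4]{ABW82} and
\cite[II.4.13, II.4.16, II.4.21]{Jan03}.

\item In any characteristic, the algebra of polynomial invariants of
representations of a quiver is generated by the coefficients of the
characteristic polynomials of oriented cycles \cite{Don94}.

\item Let $\cP$ be the category of strict polynomial functors of degree $q=p^r$,
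and let $I^{(r)}\in\cP$ be the $r$-th Frobenius twist. The functors
$J_Z=S^q(Z\otimes-)$ are injective cogenerators. Their duals $J_Z^\#$ are
projective, with $\Hom_\cP(J_Z^\#,\Psi)=\Psi(Z)$. The functor $I^{(r)}$ is
self-dual, and $\Ext^i_\cP(I^{(r)},I^{(r)})=0$ for odd $i$
\cite[Section~2 and Theorem~4.5]{FS97}.
\end{enumerate}

\begin{lemma}\label{lem:parity}
Suppose that $\dim Y_c\geq p^r+d$ for every $c$. Then, for all $a$ and $b$,
\[
 H^i\bigl(G',Y_a^{(r)}\otimes Y_b^{*(r)}\otimes\cA_d\bigr)=0
 \qquad\text{for odd }i.
\]
\end{lemma}

\begin{proof}
Let $P$ be the vector space spanned by the paths of length at most $d$ along
which $Y_a$ can be contracted with $Y_b^*$. It is graded by length. For
finite-dimensional vector spaces $Z$ and $Z'$, contraction gives a natural map
\begin{equation}\label{eq:contraction}
 \bigl[S^q(Z\otimes Z'\otimes P)\otimes\cA^{G'}\bigr]_d\longrightarrow
 \bigl(S^q(Z\otimes Y_a)\otimes S^q(Z'\otimes Y_b^*)\otimes\cA_d\bigr)^{G'}.
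\end{equation}
We claim that it is an isomorphism.

Add to the quiver a vertex $\infty$ of dimension one, with arrows contributing
the generators $Z\otimes Y_a$ and $Z'\otimes Y_b^*$. The extra factor $GL_1$
does not change the invariants, because the diagonal scalars act trivially. A
cycle through $\infty$ can be based at $\infty$, and so it contributes only a
product of contractions along paths. Thus \eqref{eq:contraction} is surjective
by (B).

By (A), the dimensions of both sides may be computed in characteristic zero.
There the target is obtained by symmetrizing invariants of tensor products with
$q+d$ factors of type $Y_c$ and $q+d$ factors of type $Y_c^*$. Since
$\dim Y_c\geq q+d$, Schur-Weyl duality says that the complete contractions form
a basis of these invariants. The symmetric groups permute this basis. Fixing
bases of $Z$ and $Z'$, an orbit is a multiset of $q$ paths with labelled ends,
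together with a multiset of oriented cycles, of total length $d$. The same
argument with $q=0$ shows that multisets of cycles index a basis of $\cA^{G'}$
in degrees at most $d$. So the two sides have equal dimension, which proves the
claim.

Choose a resolution $I^{(r)}\to J^\bullet$ by finite sums of functors $J_Z$. By
(A), the cohomology in the lemma is computed by the total complex of
\[
 \bigl(J^\bullet(Y_a)\otimes J^\bullet(Y_b^*)\otimes\cA_d\bigr)^{G'}.
\]
As $\kk$ is infinite, all morphisms between the functors $J_Z$ are linear
combinations of morphisms induced by linear maps of the spaces $Z$. So
\eqref{eq:contraction} is natural for them. Moreover,
\[
 S^q(Z\otimes Z'\otimes P)=\Hom_\cP\bigl(J_Z^\#,J_{Z'}(-\otimes P)\bigr).
\]
Our complex is therefore the part of polynomial degree $d$ of
\[
 \Hom_\cP\bigl(J^{\bullet\#},J^\bullet(-\otimes P)\bigr)\otimes\cA^{G'}.
\]
Here $J^{\bullet\#}$ is a projective resolution of $I^{(r)}$, and
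$J^\bullet(-\otimes P)$ is a resolution of $I^{(r)}\otimes P^{(r)}$. So the
cohomology is a direct summand of
$\Ext^\bullet_\cP(I^{(r)},I^{(r)})\otimes P^{(r)}\otimes\cA^{G'}$. By (C), it
vanishes in odd degrees.
\end{proof}

\subsection{Extending characteristic classes}

\begin{proposition}\label{prop:extend}
Suppose that $\dim X_a\geq p^{r+1}$ for every $a$. Let $\Gamma$ be a closed
subgroup scheme of the $r$-th Frobenius kernel of $G'$, and let
$K=\Fr^{-1}(\Gamma)$. There is a lift $W\subset R$ such that, for every
homogeneous generator $w$ of $W$, the class $\chi(w^{p^r})$ lies in the image of
the restriction $H^\bullet(K,\one)\to H^\bullet(N,\one)$.
\end{proposition}

\begin{proof}
The multiplicity spaces of $SW$ make up the algebra $\cA$ of a quiver, with one
arrow for each summand $Y_a\otimes Y_b^*$ of $\bigoplus_m\g_m^{*(1)}$. By (A),
$\Ext^1_{G'}(Y_a\otimes Y_b^*,-)$ vanishes on the summands of $\cA$. So
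Lemma~\ref{lem:model} allows us to lift $W$ to $R$ equivariantly. This gives a
$G'$-equivariant isomorphism $H^\bullet(\cD)=R\cong SW$.

Fix $m$. Put $n=(m+1)p^r$ and $Z=\g_m^{*(r+1)}$, the $r$-th twist of the
$G'$-module $\g_m^{*(1)}$. Let $\cD'=\Hom(\Pi^{\otimes n},\cD)$, which is a
complex of ordinary injective $G'$-modules. Taking $p^r$-th powers defines a
$G'$-linear map $u:Z\to H^n(\cD')$. We view it as an element of $\sE_2^{0,n}$ in
the spectral sequence
\[
 \sE_2^{i,j}=\Ext^i_{G'}\bigl(Z,H^j(\cD')\bigr)
 \Longrightarrow H^{i+j}\bigl(\Hom_{G'}(Z,\cD')\bigr).
\]
The differential $d_iu$ lies in a subquotient of $\sE_2^{i,j}$ with $j=n+1-i$.

If $i$ is even, then $j\not\equiv n\pmod2$. In this case $H^j(\cD')=0$, because
$R$ is even. Let $i$ be odd. The generators of $R$ have degree at least two, so
$H^j(\cD')$ is a direct summand of $\bigoplus_{2d\leq n}\cA_d$. Since
$n\leq p^{r+1}$, these $d$ satisfy $p^r+d\leq p^{r+1}$. Also $Z^*$ is a sum of
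modules $Y_a^{(r)}\otimes Y_b^{*(r)}$. Hence $\sE_2^{i,j}=0$ by
Lemma~\ref{lem:parity}. Thus $u$ survives, and it is represented by a
$G'$-linear map $\tilde u$ from $Z$ to the cocycles of $\cD'$.

Restrict cochains to the subgroupoid with $y\in\Gamma$ and $g\in K$, killing
differential forms of positive degree. This is a $\Gamma$-equivariant chain map
from $\cD$ to the cochain complex $C^\bullet(K,\cO(\Gamma))$. The group $\Gamma$
acts trivially on $Z$. So the image of $\tilde u$ consists of cocycles in
$C^\bullet(K,\cO(\Gamma))^\Gamma=C^\bullet(K,\one)$. Restricting them further to
$N$ is the same as applying the composite
$\cD\to D(Q_N)\to C^\bullet(N,\one)$, which induces $\chi$. This gives the
classes $\chi(w^{p^r})$.
\end{proof}

\subsection{End of proof of Theorem~\ref{thm:fg}}

The remaining steps follow the pattern of \cite{Eve91} and
\cite[Section~1]{FS97}. We use the following ordinary result. Let $\Gamma$ be a
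finite group scheme over $\kk$, let $B$ be a finitely generated commutative
$\kk$-algebra, and let $\mathcal M$ be a finitely generated $B$-module with a
$B$-linear action of $\Gamma$. Then
\begin{equation}\label{eq:classical}
 H^\bullet(\Gamma,\mathcal M)\ \text{is finitely generated over the Noetherian ring }
 H^{\ev}(\Gamma,\kk)\otimes B.
\end{equation}
This follows from \cite[Theorem~1.1]{TvdK10}, applied to the square-zero
extension $B\oplus\mathcal M$. For constant and for infinitesimal groups it goes
back to Evens and to Friedlander-Suslin.

\smallskip
\noindent\emph{Step 1: enlarging the group.}
Choose $r$ with $p^r>\dim\Hom(\one,\cO(K))$. Let $X$ be the sum of the regular
representation of $K$ and a trivial representation, so large that
$\dim X_a\geq p^{r+1}$ for all $a$. Then $K$ is a closed subgroup of $G=GL(X)$.
Let $\Gamma\subset G'$ be its image. We have $\cO(\Gamma)\subset\cO(K)$, so
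$\dim\cO(\Gamma)<p^r$. Hence the identity component $\Gamma^0$ lies in the
$r$-th Frobenius kernel of $G'$.

The group $\widetilde K=\Fr^{-1}(\Gamma)$ is finite and contains $K$. The
restriction $\Rep\widetilde K\to\Rep K$ is a surjective tensor functor, so it
preserves projective objects \cite[Theorem~2.5]{EO04}. Its right adjoint
$\operatorname{Ind}$ is therefore exact, and
\[
 \Ext^\bullet_K(\one,V)\cong
 \Ext^\bullet_{\widetilde K}(\one,\operatorname{Ind}V)
\]
as modules over $\Ext^\bullet_{\widetilde K}(\one,\one)$. So finite generation
for $\widetilde K$ implies finite generation for $K$; compare \cite{NP22}. We
may thus assume that $K=\Fr^{-1}(\Gamma)$. Then $K=K^0\rtimes\Sigma$, where
$K^0=\Fr^{-1}(\Gamma^0)$ and $\Sigma=K(\kk)\cong\Gamma(\kk)$.

\smallskip
\noindent\emph{Step 2: classes on the identity component.}
Apply Proposition~\ref{prop:extend} to $\Gamma^0$, and let $R'\subset R$ be the
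subalgebra generated by the classes $w^{p^r}$. Then $\chi(R')$ is restricted
from $K^0$. The algebra $R$ is a finitely generated module over
$R''=\Hom(\one,R')$, which is the part of $R'$ of even degree and is a finitely
generated ordinary algebra. By \eqref{eq:Nfg}, each $\Ext^\bullet_N(\one,V)$ is
a finitely generated $R''$-module.

Let $B$ be the image of
$\Ext^{\ev}_{K^0}(\one,\one)\to\Ext^\bullet_N(\one,\one)$. It is a commutative
$\Sigma$-stable subalgebra containing $\chi(R'')$. Consequently $B$ is finitely
generated, and each $\Ext^\bullet_N(\one,V)$ is a finitely generated $B$-module.

\smallskip
\noindent\emph{Step 3: norms.}
Represent a class of even degree in $\Ext^\bullet_{K^0}(\one,\one)$ by a cocycle
$x$ on a projective resolution $P_\bullet\to\one$. The tensor product of the
conjugates ${}^gP_\bullet$, $g\in\Sigma$, is a resolution of $\one$ by
$K$-modules, with $\Sigma$ permuting the factors. The map $\bigotimes_g{}^gx$ is
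$K$-linear, because $x$ has even degree. It defines a class in
$\Ext^{\ev}_K(\one,\one)$, the Evens norm, whose restriction to $K^0$ is
$\prod_gg(x)$. Therefore $\prod_gg(b)$ is restricted from $K$ for every
homogeneous $b\in B$.

Let $z$ be a closed point of $\operatorname{Spec}B$ other than the origin. By
homogeneous prime avoidance, some homogeneous $b$ of positive degree is nonzero
at all the points $gz$. So the norms of positive degree have no common zero
except the origin. Finitely many of them then generate an ideal of finite
codimension in $B$. By the graded Nakayama lemma, $B$ is a finitely generated
module over the subalgebra which they generate. We obtain a finitely generated
graded subalgebra $B'\subset\Ext^{\ev}_K(\one,\one)$ over which every
$\Ext^\bullet_N(\one,V)$ is finitely generated.

\smallskip
\noindent\emph{Step 4: the spectral sequence.}
By \eqref{eq:cartier} in degree zero, $\cO(K)$ is free over $\cO(\Gamma)$. So
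$K\to\Gamma$ is faithfully flat with kernel $N$, and by descent the $K$-modules
which are trivial on $N$ are the $\Gamma$-modules. Restriction to $N$ preserves
injectives, as in Step~1. For $V\in\Rep K$ we therefore have the
Hochschild-Serre spectral sequence
\[
 \sE_2^{i,j}=H^i\bigl(\Gamma,\Ext^j_N(\one,V)\bigr)
 \Longrightarrow\Ext^{i+j}_K(\one,V).
\]
It is a spectral sequence of modules over $H^{\ev}(\Gamma,\kk)\otimes B'$. The
algebra $B'$ acts on $\sE_2$ through its action on $\Ext^\bullet_N(\one,V)$,
which commutes with $\Gamma$. By Step~3 and \eqref{eq:classical}, $\sE_2$ is a
Noetherian module. Hence so are its subquotient $\sE_\infty$ and the abutment.

Thus $\Ext^\bullet_K(\one,V)$ is finitely generated over the image of
$H^{\ev}(\Gamma,\kk)\otimes B'$ in $\Ext^\bullet_K(\one,\one)$. Taking $V=\one$
shows that $\Ext^\bullet_K(\one,\one)$ is a finitely generated algebra.
\qed

\begin{proof}[Proof of Corollary~\ref{cor:EO}]
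A symmetric tensor functor $\cC\to\Ver_p$ extends to a $\Ver_p$-linear symmetric
tensor functor $\cC\boxtimes\Ver_p\to\Ver_p$. Tannakian reconstruction
\cite[Section~8]{Del90} identifies $\cC\boxtimes\Ver_p$ with $\Rep K$ for a
group scheme $K$ in $\Ver_p$, which is finite because $\cC$ is. Since $\Ver_p$
is semisimple, $\Ext^\bullet_\cC(\one,V)=\Ext^\bullet_K(\one,V\boxtimes\one)$,
compatibly with products. Now apply Theorem~\ref{thm:fg}.
\end{proof}

\subsection{Comparison with earlier results}

The closest earlier work is \cite{EH26}. We take from it the quantized Koszul
complex and the method for computing its homology, which rests on \cite{Eti18}.
The structure theory in \cite{ACEOPS26} uses the first Chevalley-Eilenberg
cohomology to prove rigidity of homomorphisms.

The two spectral sequences of Theorem~\ref{thm:main} are analogues of those
relating the ordinary and equivariant cohomology of a space with an action of a
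compact Lie group; see \cite{GKM98}. Proposition~\ref{prop:formal} adapts the
classical argument that cochain algebras with polynomial cohomology are formal
\cite{Mun74}. For an ordinary Frobenius kernel only $m=1$ occurs, and the
spectral sequence of Proposition~\ref{prop:modules}(ii) takes the form of that
of Friedlander-Parshall \cite{FP86}.

In Proposition~\ref{prop:extend}, the classes with $m=1$ have degree $2p^r$ and
play the role of the universal classes of \cite{FS97}. Those with $m=p-1$ have
degree $p^{r+1}$ and play the role of the additional classes of \cite{Dru16}.
The classes with $2\leq m\leq p-2$ have no counterpart in those papers. Our
construction uses strict polynomial functors only over vector spaces, and
Lemma~\ref{lem:parity} is in the spirit of the bifunctor cohomology of
\cite{FF08,TvdK10}. The complex $\cD$ is modelled on the Frobenius pushforward
of the de Rham complex of a classifying stack. For ordinary reductive groups,
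Petrov \cite{Pet25} decomposed that complex by a different method, using
Frobenius splitting.

Every finite symmetric tensor category over $\kk$ is now known to admit a
symmetric tensor functor to some higher Verlinde category $\Ver_{p^n}$
\cite{CF26,OAI26}. Corollary~\ref{cor:EO} settles the finite generation
conjecture for $n=1$. Our proof uses the semisimplicity of $\Ver_p$ throughout,
and we make no claim for $n\geq2$.

\end{document}
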